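\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\coev}{\operatorname{coev}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{what}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Two-sided cells in Coxeter groups of indefinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

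\begin{abstract}
Lusztig has classified the two-sided Kazhdan--Lusztig cells of finite and
affine Weyl groups. We consider the irreducible Coxeter groups that are
neither finite nor affine, with equal parameters. We prove that their
two-sided cells are totally ordered and are exactly the level sets of
Lusztig's $\ba$-function. The proof rests on a formula, valid in every
Coxeter group, which expresses $\ba(w)$ as an order of vanishing and
attaches a polynomial of degree $\ba(w)$ to each one-sided cell.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan and Lusztig \cite{KL} divided every Coxeter group into left, right
and two-sided cells, and ordered the cells of each kind. In the symmetric
group, the two Robinson--Schensted tableaux of a permutation give its left
and right cells, and their common shape gives its two-sided cell. Bonnaf\'e
and Iancu \cite{BI} found a description of this kind for the left cells in
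type $B_n$ with asymptotic parameters, and there too the shape gives the
two-sided cell \cite{Bo}. One would like to know what replaces the shape in
an arbitrary Coxeter group.

For equal parameters, Lusztig answered this question in two cases. The
two-sided cells of a Weyl group correspond to special representations
\cite{Lu84}. Those of an affine Weyl group correspond to unipotent classes
in the dual group \cite{Lu89}, and the order on cells is the closure order
\cite{Bez}. In both cases there are in general incomparable cells, and
several cells on which the $\ba$-function takes the same value.

All other irreducible Coxeter groups of finite rank are said to be of
\emph{indefinite type}. They include the hyperbolic reflection groups and
the Weyl groups of indefinite Kac--Moody algebras. Their cells have been
studied in particular families: in rank three by B\'edard \cite{Bed} and
by Gao and Xie \cite{GaX}, for right-angled polygons by Belolipetsky
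\cite{Bel}, and for complete Coxeter graphs by Xi \cite{Xi} and Xie
\cite{Xie}. The elements of $\ba$-value $1$ always form one cell
\cite{Lu83}. Green and Xu \cite{GrX1} found the cells of $\ba$-value $2$ in
the groups having finitely many such elements. To our knowledge, no
description valid for all groups of indefinite type was available.

This paper shows that, in indefinite type, the shape is replaced by a
single integer. For all $x$ and $y$, we prove that
\begin{equation}\label{intro1}
x\leq_{LR}y\quad\Longleftrightarrow\quad \ba(x)\geq\ba(y).
\end{equation}
So the two-sided cells are the level sets of $\ba$, and they form a chain.

The main tool holds in every Coxeter group of finite rank. Let $\lambda$
and $\mu$ be strictly dominant vectors in the reflection representation and
its dual. We prove that $\ba(w)$ is the least $m\geq0$ such that
\begin{equation}\label{intro2}
\sum_{y\leq w}(-1)^{\ell(y)}P_{y,w}(1)\,\langle y\lambda,\mu\rangle^m\neq0 .
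\end{equation}
For this $m$, the sum is a polynomial in $\mu$ times a polynomial in
$\lambda$. Up to scalars, the first factor depends only on the right cell
of $w$ and the second only on its left cell. In indefinite type these
polynomials are harmonic, and Zariski density forces those of one cell to
span all harmonic polynomials of their degree. This leads to
\eqref{intro1}.

For finite Weyl groups, \eqref{intro2} comes from the theory of primitive
ideals, and the factors are Joseph's Goldie rank polynomials
\cite{Jo,BV}. In degree $2$, the closest earlier construction is that of
the $2$-roots of Green and Xu \cite{GrX2}. Our proof uses Soergel
bimodules. Its two deep inputs are the relative hard Lefschetz theorem of
Elias and Williamson \cite{EW2} and the local hard Lefschetz theorem of
Williamson \cite{Wi}. The use of an adjunction to locate a Duflo involution
goes back to Mazorchuk and Miemietz \cite{MM}, and the density theorem is
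due to Benoist and de la Harpe \cite{BH}.

We do not determine which integers are values of $\ba$. Lusztig
conjectures that every two-sided cell meets a finite parabolic subgroup
\cite[Chap.~13]{Lu03}. Our result turns this into a statement about that
set of integers, which we leave open.

Notation is fixed in \S\ref{setup}. In \S\ref{trace} we recall the
Lefschetz theorems and define a signed trace on Soergel bimodules. This
trace is used in \S\ref{poly} to prove \eqref{intro2} (Theorem
\ref{symbol} and Corollary \ref{formula}) and a criterion for comparing
two-sided cells (Proposition \ref{criterion}). Groups of indefinite type
enter in \S\ref{indef}. The last section contains the proof of
\eqref{intro1} (Theorem \ref{main}) and its consequences.

\section{The set-up}\label{setup}

Let $(W,S)$ be a Coxeter system, with Coxeter matrix $(m_{st})$ and length
function $\ell$. The set $S$ is finite, except in Corollary
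\ref{infinite}. For $I\subseteq S$, let $W_I$ be the subgroup generated by
$I$. If it is finite, $w_I$ denotes its longest element.

\begin{what}{\bf Cells and the $\ba$-function.}
The Hecke algebra of $W$ over $\Z[v,v^{-1}]$ has standard basis $(T_w)$,
with $T_s^2=1+(v-v^{-1})T_s$, and Kazhdan--Lusztig basis
\[ C_w=\sum_{y\leq w}v^{\ell(y)-\ell(w)}P_{y,w}(v^2)\,T_y. \]
Write $C_xC_y=\sum_z h_{x,y,z}C_z$. The $h_{x,y,z}$ are invariant under
$v\mapsto v^{-1}$, and their coefficients are non-negative \cite{EW1}.
Thus $z\leq_Rw$ if and only if $C_z$ occurs in some $C_wC_y$, and
$z\leq_{LR}w$ if and only if $C_z$ occurs in some $C_xC_wC_y$. The
preorder $\leq_L$ is described similarly. The associated equivalence
relations are $\sim_R$, $\sim_{LR}$, $\sim_L$, and their classes are the
cells. We put
\[ \ba(z)=\sup_{x,y}\,\deg h_{x,y,z},\qquad
\Delta(z)=\ell(z)-2\deg P_{1,z}. \]
We shall not need to know that $\ba$ is bounded. The next lemma is
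Lusztig's \cite{Lu85}.
\end{what}

\begin{lem}\label{monotone}
If $z\leq_{LR}w$, then $\ba(z)\geq\ba(w)$.
\end{lem}

\begin{proof}
By symmetry we may assume that $z\neq w$ and $h_{s,w,z}\neq0$ for some
$s\in S$. Then $sw>w$. Suppose that $h_{x,y,w}$ is non-zero of degree $k$.
Then $sx>x$, so $C_sC_x$ is a combination of the $C_{x'}$ with constant
coefficients. By positivity, the coefficient of $C_z$ in $C_sC_xC_y$ has
degree at least $k$. Hence so does some $h_{x',y,z}$.
\end{proof}

\begin{what}{\bf The action on polynomials.}
Let $\fh$ be a real vector space with linearly independent vectors
$\alpha_s^\vee\in\fh$ and linearly independent forms $\alpha_s\in\fh^*$
$(s\in S)$ such that
\[ \langle\alpha_t,\alpha_s^\vee\rangle=-2\cos(\pi/m_{st}). \]
We take $\fh$ of minimal dimension, as in \cite{So,EW1}. The group $W$
acts faithfully on $\fh^*$ by
$s(\lambda)=\lambda-\langle\lambda,\alpha_s^\vee\rangle\alpha_s$, and
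dually on $\fh$. We call $\lambda\in\fh^*$ \emph{strictly dominant} if
$\langle\lambda,\alpha_s^\vee\rangle>0$ for all $s$. Strict dominance in
$\fh$ is defined in the same way using the $\alpha_s$.

Let $R=\Sym(\fh^*)$ and $R_m=\Sym^m(\fh^*)$. We are interested in the
action on $R$ of the elements
\[ \sigma_w=\sum_{y\leq w}(-1)^{\ell(y)}P_{y,w}(1)\,y\ \in\ \Z W. \]
The element $\sigma_w$ is the image of $C_w$ under the ring homomorphism
$v\mapsto1$, $T_s\mapsto-s$. In particular,
\begin{equation}\label{mult}
\sigma_s=1-s,\qquad \sigma_x\sigma_y=\sum_zh_{x,y,z}(1)\,\sigma_z .
\end{equation}
\end{what}

\begin{exmp}\label{longest}
If $W_I$ is finite, then $\sigma_{w_I}$ is the antisymmetrizer of $W_I$.
It kills $R_m$ for $m<\ell(w_I)$. It maps $R_{\ell(w_I)}$ onto the line
spanned by the product of the positive roots of $W_I$. Since
$\ba(w_I)=\ell(w_I)$, this is the model for Theorem \ref{symbol}.
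\end{exmp}

\section{A signed trace on Soergel bimodules}\label{trace}

\begin{what}{\bf Soergel bimodules.}
In this section and the next, degrees of maps refer to the grading of $R$
in which $R_m$ has degree $2m$. For graded $R$-bimodules, we write $B(k)$
for the shift with $B(k)^i=B^{i+k}$, and $BB'$ for $B\otimes_RB'$. The
space of bimodule maps of degree $k$ is
$\Hom^k(B,B')=\Hom^0(B,B'(k))$, and $\Hom^\bullet$ is the sum over all $k$.

Soergel bimodules are the direct sums of shifts of summands of products of
the bimodules $B_s=R\otimes_{R^s}R(1)$. They are free of finite rank as
right $R$-modules and satisfy the Krull--Schmidt theorem. Up to shift, the
indecomposable ones are the $B_w$ $(w\in W)$, with $B_1=R$. The following
facts are due to Soergel \cite{So} and to Elias and Williamson \cite{EW1}.
\begin{itemize}
\item[(S1)] The multiplicity of $B_z(k)$ in $B_xB_y$ is the coefficient of
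$v^k$ in $h_{x,y,z}$.
\item[(S2)] We have $\Hom^k(B_x,B_y)=0$ for $k<0$. The space
$\Hom^0(B_x,B_y)$ is $\R$ if $x=y$ and is $0$ otherwise.
\item[(S3)] The $R$-modules $\Hom^\bullet(R,B_z)$ and
$\Hom^\bullet(B_z,R)$ are free. The generators of each lie in degrees
$\ell(z)-2i$, with multiplicity the coefficient of $q^i$ in $P_{1,z}(q)$.
In particular, the lowest degree is $\Delta(z)$.
\item[(S4)] Let $Q$ be the fraction field of $R$. For a Soergel bimodule
$B$ we have $B\otimes_RQ=\bigoplus_{y\in W}B^{[y]}$, where $br=y(r)b$ for
$b\in B^{[y]}$ and $r\in R$. If $B=B_w$, then
$\dim_QB^{[y]}=P_{y,w}(1)$.
\end{itemize}

Let $B^\vee$ be the bimodule of right $R$-linear maps $\psi\colon B\to R$,
with $(r\psi r')(b)=r\psi(r'b)$. We identify $B'^\vee B^\vee$ with
$(BB')^\vee$ by sending $\psi'\otimes\psi$ to the map
$b\otimes b'\mapsto\psi'(\psi(b)b')$. Put
$\partial_s(f)=(f-s(f))/\alpha_s$. The elements of $B_s^\vee$ are sums of
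maps
\begin{equation}\label{duals}
f\otimes g\longmapsto\partial_s(rf)\,r'g\qquad(r,r'\in R),
\end{equation}
and $B_s^\vee\cong B_s$. It follows that $B_w^\vee\cong B_{w^{-1}}$. As
usual,
\begin{equation}\label{adjunction}
\Hom^k(R,B'B^\vee)\cong\Hom^k(B,B').
\end{equation}
The identity of $B$ corresponds to the map $\coev_B\colon R\to BB^\vee$,
$1\mapsto\sum_ie_i\otimes e_i^*$. Here $(e_i)$ is a basis of $B$ as a right
module and $(e_i^*)$ is the dual basis.
\end{what}

\begin{what}{\bf Two Lefschetz theorems.}
The first theorem is about products. We state it for one isomorphism class
of summands at a time.

\begin{thm}[Elias--Williamson \cite{EW2}]\label{relHL}
Let $\lambda\in\fh^*$ be strictly dominant, let $x,y,z\in W$ and let
$k\geq0$. Decompose $B_xB_y$ into indecomposable summands, and let $M_j$ be
the sum of those isomorphic to $B_z(j)$. Then the component
$M_k\to M_{-k}(2k)$ of the map
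$b\otimes b'\mapsto b\lambda^k\otimes b'$ is an isomorphism.
\end{thm}

The second is about stalks, and we only need it at the identity element.
The costalk of $B_z$ at $1$ is $\Hom^\bullet(R,B_z)$. The stalk is the
graded $R$-dual of $\Hom^\bullet(B_z,R)$. Composition defines a map from
the costalk to the stalk.

\begin{thm}[Williamson \cite{Wi}]\label{locHL}
Let $\mu\in\fh$ be strictly dominant. Let $\zeta$ be an indeterminate of
degree $2$, and map $R$ to $\R[\zeta]$ by
$\lambda\mapsto\langle\lambda,\mu\rangle\zeta$. Let $N_!\to N$ be obtained
by this extension of scalars from the map from the costalk to the stalk of
$B_z$ at $1$, and let $K$ be its cokernel. Then
$\zeta^i\colon K^{-i-1}\to K^{i-1}$ is an isomorphism for all $i\geq0$.
\end{thm}
\end{what}

\begin{what}{\bf The trace.}
Let $B$ be a Soergel bimodule. For $b\in B$, write $b=\sum_yb_y$ with
$b_y\in B^{[y]}$. For $\psi\in B^\vee$ and $\varphi\in\End^\bullet(B)$,
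define elements of $Q$ by
\[ [b,\psi]=\sum_y(-1)^{\ell(y)}\,y\bigl(\psi(b_y)\bigr),\qquad
\Tr(\varphi)=\sum_y(-1)^{\ell(y)}\,
y\bigl(\operatorname{tr}(\varphi\,|\,B^{[y]})\bigr). \]
Here $\psi$ is extended by right $Q$-linearity, and $B^{[y]}$ is viewed as
a right $Q$-vector space. By (S4), we have
\begin{equation}\label{trsigma}
\Tr(\text{right multiplication by $f$ on $B_w$})=\sigma_w(f)
\qquad(f\in R).
\end{equation}
The next lemma is an explicit form of the familiar pivotal structure on
Soergel bimodules.

\begin{lem}\label{tracelemma}
Let $B$ and $B'$ be Soergel bimodules.
\begin{itemize}
\item[(a)] The rule $b\otimes\psi\mapsto[b,\psi]$ defines a bimodule map
$\ev_B\colon BB^\vee\to R$ of degree $0$.
\item[(b)] For $\varphi\in\End^\bullet(B)$, the map
$\ev_B\circ(\varphi\otimes1)\circ\coev_B$ is multiplication by
$\Tr(\varphi)$.
\item[(c)] For $\varphi\in\End^j(BB')$, there is
$\varphi'\in\End^j(B)$ such that $\Tr(\varphi)=\Tr(\varphi')$.
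\end{itemize}
\end{lem}

\begin{proof}
(a) The definition gives $[br,\psi]=[b,r\psi]$ and
$[rb,\psi]=[b,\psi r]=r[b,\psi]$ for $r\in R$. It also shows that the
pairing preserves degrees. We must check that its values lie in $R$.

First let $B=B_s$, let $b=f\otimes g$, and let $\psi$ be the map
\eqref{duals}. Then $\psi(b_1)=rfr'g/\alpha_s$ and
$\psi(b_s)=-s(rf)r'g/\alpha_s$. Hence
$[b,\psi]=rf\,\partial_s(r'g)\in R$.

Next, $(BB')^{[x]}$ is the sum of the $B^{[y]}\otimes B'^{[y']}$ with
$yy'=x$. For $b\in B$ and $b'\in B'$, we have
\[ yy'\bigl(\psi'(\psi(b_y)b'_{y'})\bigr)
=y\bigl(\psi(b_y)\cdot y'(\psi'(b'_{y'}))\bigr). \]
Summing with signs, we obtain
\begin{equation}\label{tensor}
[b\otimes b',\psi'\otimes\psi]=\bigl[\,b\cdot[b',\psi'],\,\psi\,\bigr].
\end{equation}
So integrality passes to products. It clearly passes to shifts, sums and
summands.

(b) The image of $1$ is $\sum_i[\varphi(e_i),e_i^*]$, and
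$\sum_ie_i^*(\varphi(e_i)_y)$ is the trace of $\varphi$ on $B^{[y]}$.

(c) Take
$\varphi'=(1\otimes\ev_{B'})\circ(\varphi\otimes1)\circ(1\otimes\coev_{B'})$.
By \eqref{tensor}, $\ev_{BB'}=\ev_B\circ(1\otimes\ev_{B'}\otimes1)$. We
also have $\coev_{BB'}=(1\otimes\coev_{B'}\otimes1)\circ\coev_B$. Now apply
(b).
\end{proof}
\end{what}

\section{Polynomials attached to cells}\label{poly}

\begin{what}{\bf The Duflo summand.}\label{duflo}
Fix $w\in W$. Identify $B_w^\vee$ with $B_{w^{-1}}$, and fix a
decomposition of $B_wB_{w^{-1}}$ into indecomposable summands. We show that
$\coev_{B_w}$ and $\ev_{B_w}$ each involve only one summand.

\begin{prop}\label{summand}
The number $a=\ba(w)$ is finite, and there is an element $d\sim_Rw$ with
the following properties.
\begin{itemize}
\item[(a)] We have $\Delta(d)=a$. The spaces $\Hom^a(R,B_d)$ and
$\Hom^a(B_d,R)$ have dimension $1$.
\item[(b)] The bimodule $B_d(a)$ occurs once in $B_wB_{w^{-1}}$. It is the
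only summand that receives a non-zero map of degree $0$ from $R$.
\item[(c)] The bimodule $B_d(-a)$ occurs once in $B_wB_{w^{-1}}$. It is the
only summand that has a non-zero map of degree $0$ to $R$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{adjunction} and (S2), there is no map $R\to B_xB_y$ of negative
degree. If $B_z(k)$ is a summand of $B_xB_y$, then (S3) gives such a map of
degree $\Delta(z)-k$. Hence $\ba(z)\leq\Delta(z)$ for all $z$.

Again by \eqref{adjunction} and (S2), $\Hom^0(R,B_wB_{w^{-1}})$ has
dimension $1$. So exactly one summand $B_d(k)$ receives a non-zero map of
degree $0$ from $R$, and $\dim\Hom^k(R,B_d)=1$. We have
$\Delta(d)\leq k\leq\ba(d)\leq\Delta(d)$, so these numbers are equal.
Moreover $d\leq_Rw$.

The identity of $B_w$ is the composite
\[ B_w\longrightarrow B_wB_w^\vee B_w\longrightarrow B_w \]
of $\coev_{B_w}\otimes1$ and the map
$b\otimes\psi\otimes b'\mapsto b\,\psi(b')$. Since $\coev_{B_w}$ factors
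through $B_d(k)$, we see that $B_w$ is a summand of $B_d(k)B_w$. Thus
$w\leq_Rd$. Lemma \ref{monotone} now gives $a=\ba(d)=k$.

This proves (b) and the assertions of (a) about $\Delta(d)$ and
$\Hom^a(R,B_d)$. The rest follows by symmetry. Indeed, $B_z(j)$ and
$B_z(-j)$ have the same multiplicity by (S1), and
$\dim\Hom^0(B_z(-j),R)=\dim\Hom^0(R,B_z(j))$ by (S3).
\end{proof}

Let $\iota$ be the inclusion of the summand $B_d(a)$ and let $\pi$ be the
projection onto the summand $B_d(-a)$. By the proposition,
\[ \coev_{B_w}=\iota\circ\eta,\qquad \ev_{B_w}=\varepsilon\circ\pi \]
for some $\eta\in\Hom^a(R,B_d)$ and $\varepsilon\in\Hom^a(B_d,R)$. Distinct
elements of $W$ act on $R$ by linearly independent operators, so
$\sigma_w(R)\neq0$. By \eqref{trsigma} and Lemma \ref{tracelemma}(b), both
$\eta$ and $\varepsilon$ are therefore non-zero. We define
\[ p_w=(\varepsilon\circ\eta)(1)\in R_a. \]

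\begin{lem}\label{nonzero}
If $\mu\in\fh$ is strictly dominant, then $p_w(\mu)\neq0$.
\end{lem}

\begin{proof}
Apply Theorem \ref{locHL} to $B_d$. By (S3) and Proposition
\ref{summand}(a), the degree $a$ part of $N_!$ is spanned by $\eta$. Let
$n\in N^a$ be the image of $\eta$. The surjectivity of
$\zeta^{a+1}\colon K^{-a-2}\to K^a$ means that
\[ N^a=\zeta^{a+1}N^{-a-2}+\R n. \]
The map $\varepsilon$ belongs to a homogeneous basis of
$\Hom^\bullet(B_d,R)$. So evaluation at $\varepsilon$ is a surjection
$N\to\R[\zeta]$ of degree $a$. It is non-zero on $N^a$, and it vanishes on
$N^{-a-2}$ for degree reasons. Hence it is non-zero on $n$. Its value on
$n$ is $p_w(\mu)\zeta^a$.
\end{proof}
\end{what}

\begin{what}{\bf The $\ba$-function as an order of vanishing.}
We keep this notation. For $\varphi\in\End^j(B_w)$, put
\[ \varphi^\natural=\pi\circ(\varphi\otimes1)\circ\iota\ \in\
\End^{j-2a}(B_d). \]
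By Lemma \ref{tracelemma}(b), $\Tr(\varphi)$ is the value at $1$ of
$\varepsilon\circ\varphi^\natural\circ\eta$. By (S2), $\varphi^\natural$ is
zero if $j<2a$ and is a scalar if $j=2a$. Therefore
\begin{equation}\label{key}
\Tr(\varphi)=0\quad\text{if $j<2a$},\qquad
\Tr(\varphi)=\varphi^\natural\,p_w\quad\text{if $j=2a$}.
\end{equation}

\begin{thm}\label{symbol}
Let $(W,S)$ be any Coxeter system of finite rank, let $w\in W$, and put
$a=\ba(w)$.
\begin{itemize}
\item[(a)] We have $\sigma_w(R_m)=0$ for $m<a$.
\item[(b)] We have $\sigma_w(R_a)=\R p_w\neq0$. If $\lambda\in\fh^*$ and
$\mu\in\fh$ are strictly dominant, then $\sigma_w(\lambda^a)$ does not
vanish at $\mu$.
\item[(c)] If $x\sim_Rw$, then $\R p_x=\R p_w$.
\end{itemize}
\end{thm}

\begin{proof}
Apply \eqref{key} to right multiplication by $f\in R_m$, and use
\eqref{trsigma}. This gives (a) and the inclusion
$\sigma_w(R_a)\subseteq\R p_w$.

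Now take $f=\lambda^a$. The bimodules $B_d(a)$ and $B_d(-a)$ each occur
once in $B_wB_{w^{-1}}$. So the scalar $\varphi^\natural$ is the component
considered in Theorem \ref{relHL}, and it is non-zero. Together with Lemma
\ref{nonzero}, this proves (b).

For (c), note that $\ba(x)=a$ and that a shift of $B_x$ is a summand of
some $B_wB_y$. Given $f\in R_a$, let $\varphi\in\End^{2a}(B_wB_y)$ be right
multiplication by $f$ on this summand and zero on a complement. Then
$\Tr(\varphi)=\sigma_x(f)$. By Lemma \ref{tracelemma}(c) and \eqref{key},
this lies in $\R p_w$. It remains to apply (b) to $x$.
\end{proof}

The roles of $\fh$ and $\fh^*$ can be exchanged. We write
$p_w^\vee\in\Sym^{\ba(w)}(\fh)$ for the polynomial obtained in this way.

\begin{cor}\label{formula}
For $w\in W$ and $m\geq0$, put
\[ F_{w,m}(\lambda,\mu)=\sum_{y\leq w}(-1)^{\ell(y)}P_{y,w}(1)\,
\langle y\lambda,\mu\rangle^m\qquad(\lambda\in\fh^*,\ \mu\in\fh). \]
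\begin{itemize}
\item[(a)] If $\lambda$ and $\mu$ are strictly dominant, then $\ba(w)$ is
the least $m$ such that $F_{w,m}(\lambda,\mu)\neq0$.
\item[(b)] There is a constant $c\neq0$ such that
$F_{w,\ba(w)}(\lambda,\mu)=c\,p_w(\mu)\,p^\vee_{w^{-1}}(\lambda)$. Up to
scalars, $p_w$ depends only on the right cell of $w$, and
$p^\vee_{w^{-1}}$ only on its left cell.
\end{itemize}
\end{cor}

\begin{proof}
The number $F_{w,m}(\lambda,\mu)$ is the value of $\sigma_w(\lambda^m)$ at
$\mu$. Since $P_{y^{-1},w^{-1}}=P_{y,w}$, it is also the value of
$\sigma_{w^{-1}}(\mu^m)$ at $\lambda$. Apply Theorem \ref{symbol} to both
expressions.
\end{proof}

\begin{rem}\label{parabolic}
Let $w\in W_I$. The element $d$ of Proposition \ref{summand} is the unique
one with $\deg h_{w,w^{-1},d}=\Delta(d)$. It lies in $W_I$ and can be
computed there. So $\ba(w)=\Delta(d)$ is the same in $W_I$ as in $W$.
\end{rem}
\end{what}

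\begin{what}{\bf Comparing two-sided cells.}
For $y\in W$, let $\fa_y$ be the smallest $W$-stable ideal of $R$ that
contains $p_y$. It is a graded ideal.

\begin{prop}\label{criterion}
Let $x,y\in W$. If $\sigma_x$ does not vanish on $\fa_y\cap R_{\ba(x)}$,
then $x\leq_{LR}y$.
\end{prop}

\begin{proof}
Let $\mathcal I$ be the class of direct sums of shifts of the $B_z$ with
$z\leq_{LR}y$. By (S1), it is stable under multiplication on either side by
any Soergel bimodule. Let $\mathfrak b$ be the set of $f\in R$ such that
multiplication by $f$ on $R$ factors through a member of $\mathcal I$. This
is a graded ideal of $R$. It contains $p_y$, by the definition of $p_y$.

Let $f\in\mathfrak b$ be homogeneous and let $w\in W$. Write $f_w$ for the
endomorphism $b\otimes b'\mapsto bf\otimes b'$ of
$B_wB_{w^{-1}}=B_w\,R\,B_{w^{-1}}$. It factors through $B_wMB_{w^{-1}}$ for
some $M\in\mathcal I$, hence through a member of $\mathcal I$. Taking
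$w=s\in S$ and using Lemma \ref{tracelemma}(b), we find that
$f-s(f)=\sigma_s(f)\in\mathfrak b$. So $\mathfrak b$ is $W$-stable, and
$\fa_y\subseteq\mathfrak b$.

Now choose $f\in\fa_y\cap R_{\ba(x)}$ with $\sigma_x(f)\neq0$, and use the
notation of \ref{duflo} for the element $x$. By \eqref{key}, the map
$\pi\circ f_x\circ\iota$ is a non-zero multiple of the identity of $B_d$.
It factors through a member of $\mathcal I$, so a shift of $B_d$ is a
summand of that member. Thus $d\leq_{LR}y$. Since $x\sim_Rd$, the result
follows.
\end{proof}
\end{what}

\section{Groups of indefinite type}\label{indef}

Let $V\subseteq\fh^*$ be the span of the $\alpha_s$. It carries the
$W$-invariant Tits form, given by $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$.
An irreducible Coxeter group is finite or affine exactly when this form is
positive semidefinite. We make the following assumption until the end of
Corollary \ref{meets}.

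\begin{quotation}
{\bf Hypothesis.} \emph{The Coxeter system $(W,S)$ is irreducible of
finite rank, and $W$ is neither finite nor affine.}
\end{quotation}

Let $\bar V$ be the quotient of $V$ by the radical of the form, and let
$r=\dim\bar V$. The form on $\bar V$ is non-degenerate and indefinite. The
image of $\alpha_s$ in $\bar V$ is still denoted by $\alpha_s$.

\begin{what}{\bf Dominant vectors and Zariski density.}
Two properties of these groups will be used. The first fails in affine
type, and the second fails in finite type of rank at least $2$.

\begin{lem}\label{rho}
There are strictly dominant vectors $\rho\in V$ and
$\rho^\vee\in\sum_s\R\alpha_s^\vee$.
\end{lem}

\begin{proof}
The Gram matrix of the $\alpha_s$ is $1-M$, where $M$ is symmetric,
irreducible and has non-negative entries. Since $1-M$ is not positive
semidefinite, the Perron--Frobenius eigenvalue of $M$ is greater than $1$.
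Let $(u_s)$ be an eigenvector for it with positive entries. Then
$\rho=-\sum u_s\alpha_s$ and $\rho^\vee=-\sum u_s\alpha_s^\vee$ are
strictly dominant.
\end{proof}

The second property is due to Benoist and de la Harpe \cite{BH}. We include
a proof of the form that we need.

\begin{prop}\label{dense}
The image of $W$ is Zariski dense in the orthogonal group
$\mathrm O(\bar V)$.
\end{prop}

\begin{proof}
The image of $\rho$ in $\bar V$ has trivial stabilizer in $W$, because its
inner products with the roots detect the inversions of any element. So the
image of $W$ is infinite, and the Lie algebra $\fg$ of its closure is
non-zero. As $W$ contains reflections, it is enough to prove that
$\fg=\mathfrak{so}(\bar V)$.

Identify $\mathfrak{so}(\bar V)$ with $\Lambda^2\bar V$ by
$(u\wedge u')(x)=(u,x)u'-(u',x)u$. For $\xi\in\fg$ we have
$\xi-s\xi s=2\,\alpha_s\wedge\xi(\alpha_s)$. Hence the space
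\[ U_s=\{u\in\alpha_s^\perp\mid\alpha_s\wedge u\in\fg\} \]
contains $\xi(\alpha_s)$ for all $\xi\in\fg$. In particular some $U_s$ is
non-zero.

We claim that $U_s\neq0$ implies $U_s=\alpha_s^\perp$. For $t\neq s$, put
$c_t=(\alpha_s,\alpha_t)$ and $\beta_t=\alpha_t-c_t\alpha_s$. The $\beta_t$
span $\alpha_s^\perp$. Let $u\in U_s$ and $\xi=\alpha_s\wedge u$. Then
$\xi'=\alpha_t\wedge\xi(\alpha_t)$ lies in $\fg$, and
\[ \xi'(\alpha_s)=c_t^2\,u+(u,\beta_t)\,\beta_t . \]
So $\beta_t\in U_s$ whenever $(u,\beta_t)\neq0$. If $u\neq0$, this happens
for some $t$, since the form is non-degenerate on $\alpha_s^\perp$.
Moreover, for distinct $t,t'\in S\setminus\{s\}$, the number
\[ (\beta_t,\beta_{t'})=(\alpha_t,\alpha_{t'})-c_tc_{t'} \]
is negative if $t$ and $t'$ are adjacent in the Coxeter graph, or if both
are adjacent to $s$. These pairs connect $S\setminus\{s\}$. Thus $U_s$
contains every $\beta_t$, and the claim is proved.

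It follows that $\alpha_s\wedge\bar V\subseteq\fg$ for one $s$. Let
$t\in S$. If $\alpha_t$ is proportional to $\alpha_s$ in $\bar V$, then
$U_t=U_s$. Otherwise $U_t$ contains the non-zero vector
$(\alpha_s\wedge\alpha_t)(\alpha_t)$. By the claim,
$\alpha_t\wedge\bar V\subseteq\fg$ for all $t$, as required.
\end{proof}
\end{what}

\begin{what}{\bf Harmonic polynomials.}
Put $\bar R=\Sym(\bar V)$ and $\bar R_m=\Sym^m(\bar V)$, with
$\bar R_m=0$ for $m<0$. The $W$-algebra $\bar R$ is a quotient of the
subalgebra $\Sym(V)$ of $R$. We write $f\mapsto\bar f$ for the quotient
map. Let $\Omega\in\bar R_2$ be the invariant element dual to the form, and
let $H_m\subseteq\bar R_m$ be the kernel of the Laplace operator.
Classically, $H_m$ is an absolutely irreducible $\mathrm O(\bar V)$-module,
and
\begin{equation}\label{harmonic}
\bar R_m=H_m\oplus\Omega\,\bar R_{m-2}.
\end{equation}
By Proposition \ref{dense}, $H_m$ is an irreducible $W$-module.

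\begin{prop}\label{harm}
Let $w\in W$ and $a=\ba(w)$. Then $p_w\in\Sym^a(V)$, and $\bar p_w$ is a
non-zero element of $H_a$. Moreover,
\[ \sigma_w(\Omega\,\bar R_{a-2})=0\qquad\text{and}\qquad
\sigma_w(\bar R_a)=\sigma_w(H_a)=\R\bar p_w . \]
\end{prop}

\begin{proof}
By Theorem \ref{symbol}(b), $p_w$ is a non-zero multiple of
$\sigma_w(\rho^a)$, which lies in $\Sym^a(V)$. The radical of the Tits form
vanishes on every $\alpha_s^\vee$. So evaluation at $\rho^\vee$, restricted
to $\Sym(V)$, factors through $\bar R$. Since $p_w(\rho^\vee)\neq0$, we get
$\bar p_w\neq0$ and $\sigma_w(\bar R_a)=\R\bar p_w$.

As $\Omega$ is invariant, Theorem \ref{symbol}(a) gives
$\sigma_w(\Omega\bar R_{a-2})=\Omega\,\sigma_w(\bar R_{a-2})=0$. By
\eqref{harmonic}, it follows that
$\R\bar p_w=\sigma_w(H_a)\subseteq H_a$.
\end{proof}
\end{what}

\section{Main result and consequences}\label{last}

\begin{what}{\bf The order on two-sided cells.}
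We can now compare any two elements of $W$.

\begin{thm}\label{main}
Let $(W,S)$ be an irreducible Coxeter system of finite rank that is neither
finite nor affine. For all $x,y\in W$, we have
\[ x\leq_{LR}y\quad\Longleftrightarrow\quad\ba(x)\geq\ba(y). \]
In particular, $x\sim_{LR}y$ if and only if $\ba(x)=\ba(y)$, and the
two-sided cells of $W$ are totally ordered.
\end{thm}

\begin{proof}
One implication is Lemma \ref{monotone}. For the other, put $m=\ba(x)$ and
$a=\ba(y)$, and assume that $m\geq a$.

Let $\bar\fa$ be the image of $\fa_y\cap\Sym(V)$ in $\bar R$. It is a
graded $W$-stable ideal. By Proposition \ref{harm}, it contains the
non-zero element $\bar p_y$ of $H_a$. Since $H_a$ is an irreducible
$W$-module, $H_a\subseteq\bar\fa$. Multiplying the decomposition
\eqref{harmonic} of $\bar R_a$ by $\bar R_{m-a}$, we obtain
\[ \bar R_m=(\bar\fa\cap\bar R_m)+\Omega\,\bar R_{m-2}. \]
By Proposition \ref{harm} again, $\sigma_x$ vanishes on
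$\Omega\bar R_{m-2}$ but not on $\bar R_m$. So it does not vanish on
$\bar\fa\cap\bar R_m$, and hence not on $\fa_y\cap R_m$. Proposition
\ref{criterion} gives $x\leq_{LR}y$.
\end{proof}

Together with Corollary \ref{formula}, this describes the two-sided cells
explicitly. The cell of $w$ is determined by the order of vanishing at
$u=0$ of the function
\[ u\longmapsto\sum_{y\leq w}(-1)^{\ell(y)}P_{y,w}(1)\,
e^{u\,(y\rho,\rho)} , \]
and a larger order of vanishing means a lower cell.
\end{what}

\begin{what}{\bf Consequences.}
The first corollary shows that the spaces $H_a$ play the part of Lusztig's
special representations.

\begin{cor}\label{special}
Let $\mathbf c$ be the two-sided cell on which $\ba$ takes the value $a$.
The polynomials $\bar p_w$ $(w\in\mathbf c)$ span $H_a$. Consequently
$\mathbf c$ contains at least
\[ \dim H_a=\binom{r+a-1}{r-1}-\binom{r+a-3}{r-1} \]
left cells, where the last term is $0$ if $a<2$.
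\end{cor}

\begin{proof}
The span is $\sum_{w\in\mathbf c}\sigma_w(\bar R_a)$, which is a non-zero
subspace of $H_a$. For $w\in\mathbf c$ and $s\in S$, the product
$\sigma_s\sigma_w$ is a combination of the $\sigma_z$ with $\ba(z)\geq a$,
by \eqref{mult} and Lemma \ref{monotone}. If $\ba(z)>a$, then $\sigma_z$
kills $\bar R_a$. If $\ba(z)=a$, then $z\in\mathbf c$. So the span is
$W$-stable, and it equals $H_a$.

By Theorem \ref{symbol}(c), each right cell contributes one line. Finally,
inversion preserves $\ba$, so it exchanges the left and the right cells in
$\mathbf c$.
\end{proof}

The second corollary follows at once from Theorem \ref{main}, Remark
\ref{parabolic} and Example \ref{longest}.

\begin{cor}\label{meets}
Let $I,J\subseteq S$.
\begin{itemize}
\item[(a)] A two-sided cell of $W$ meets $W_I$ if and only if its
$\ba$-value is a value of the $\ba$-function of $W_I$. The intersection is
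then a level set of that function.
\item[(b)] If $W_I$ and $W_J$ are finite, then $w_I\leq_{LR}w_J$ if and
only if $\ell(w_I)\geq\ell(w_J)$.
\end{itemize}
\end{cor}

\begin{exmp}
Let the Coxeter graph be a simply laced star with $k$ leaves
$s_1,\dots,s_k$. For $k=4$ the group is of type $\widetilde D_4$. The
elements $s_1s_2$, $s_1s_3$ and $s_1s_4$ then lie in three incomparable
two-sided cells of $\ba$-value $2$. For $k\geq5$ the group is of indefinite
type. All elements of $\ba$-value $2$ now form one cell, which contains at
least $k(k+3)/2$ left cells.
\end{exmp}

The assumption on the rank can be removed. Recall that $W$ is
\emph{locally finite} if $W_I$ is finite for every finite $I\subseteq S$.

\begin{cor}\label{infinite}
Let $(W,S)$ be an irreducible Coxeter system of arbitrary rank that is
neither locally finite nor affine. Then $x\leq_{LR}y$ if and only if
$\ba(x)\geq\ba(y)$.
\end{cor}

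\begin{proof}
We may assume that $S$ is infinite. A connected Coxeter graph that properly
contains an affine or indefinite one is indefinite. So $W$ is the directed
union of its irreducible standard parabolic subgroups of finite rank and
indefinite type. By Remark \ref{parabolic}, their $\ba$-functions are the
restrictions of that of $W$. The relation $x\leq_{LR}y$ holds in $W$ if and
only if it holds in one of these subgroups. Now apply Theorem \ref{main}.
\end{proof}
\end{what}

\begin{what}{\bf Final remarks.}
Three questions are not settled by these results.

\medskip

{\bf 1.} In indefinite type, what remains of the classification is to
determine the set $\ba(W)$. It contains $\ba(W_I)$ for every finite $W_I$.
By Corollary \ref{meets}, Lusztig's conjecture that every two-sided cell
meets a finite parabolic subgroup is equivalent to the assertion that there
are no other values.

\medskip

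{\bf 2.} The pair of lines $(\R p_w,\,\R p^\vee_{w^{-1}})$ resembles the
pair of Robinson--Schensted tableaux of a permutation. In finite Weyl
groups, Goldie rank polynomials separate the one-sided cells \cite{Jo}. We
do not know whether $\R p_w$ determines the right cell of $w$ in every
Coxeter group.

\medskip

{\bf 3.} For unequal parameters, the statement of Theorem \ref{main} has to
be modified. Let $S=\{s,t,u\}$ with $m_{st}=2$ and $m_{su}=m_{tu}=\infty$,
and give $s,t,u$ the weights $1,1,2$. By \cite{GaX}, the $\ba$-function is
monotone. Since $\ba(u)=\ba(st)=2$, the only elements of $\ba$-value $1$
are $s$ and $t$. They have different descent sets, so $\{s\}$ and $\{t\}$
are distinct two-sided cells. We do not know the correct statement for
general weights.
\end{what}

\end{document}
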